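\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{tikz}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\source}{\mathcal{S}}
\newcommand{\na}{\nabla}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\tg}{\widetilde{\Gamma}}
\newcommand{\wh}{\widehat}

\numberwithin{equation}{section}
\numberwithin{figure}{section}

\title[$C^{1,1}$ isometric embeddings of complete negatively curved surfaces]{Proper $C^{1,1}$ isometric embeddings of complete negatively curved surfaces into $\R^3$}
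\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete simply connected surface of Gauss curvature $\kappa<0$ admits a proper isometric embedding into $\R^3$ with locally Lipschitz derivative, provided that $\operatorname{div}(|\kappa|^{1/4}\na r)>0$, where $r$ is the distance from some point. This covers the whole hyperbolic plane, for which $C^2$ regularity is impossible, and every metric for which $r^4|\kappa|$ is non-decreasing along the rays. No decay of $\kappa$ and no bound on its angular derivatives are required. We also embed all complete hyperbolic annuli, and we obtain global $C^{1,1}$ isometric immersions under hypotheses at infinity only. The surfaces are piecewise smooth. They are built in layers from thin solutions of the Goursat problem, and self-intersections are excluded by keeping track of a ruled continuation to infinity.
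\end{abstract}

\maketitle

\section{Introduction}

Which complete surfaces $(\M,g)$ of negative Gauss curvature $\kappa$ can be realised in $\R^3$? Hilbert \cite{hilbert} showed that the hyperbolic plane $\HH^2$ has no smooth isometric immersion. Efimov \cite{efimov1} excluded $C^2$ immersions of all complete surfaces with $\kappa\leq-1$, and later \cite{efimov2} he found obstructions even when $|\kappa|$ decays like the inverse square of the distance. Yau \cite{yau} asked for sufficient conditions under which a complete negatively curved surface can be isometrically embedded in $\R^3$. The work on this question falls into three groups, according to the regularity demanded of the map $f:\M\to\R^3$ in the equation
\begin{equation}\label{isometry}
\dd f\cdot\dd f=g.
\end{equation}

At low regularity Eq.\,\eqref{isometry} is flexible. The theorem of Nash \cite{nash} and Kuiper \cite{kuiper} provides $C^1$ isometric embeddings of $\HH^2$; see Borrelli--Denis--Lazarus--Theilli\`ere--Thibert \cite{bdltt} for an explicit one. For immersions of compact discs, convex integration reaches $C^{1,\alpha}$ for $\alpha<1/5$ by De Lellis--Inauen--Sz\'ekelyhidi \cite{dis}, and for $\alpha<1/3$ by Cao--Hirsch--Inauen \cite{chi}. This method gives no control of the second fundamental form.

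In the smooth class one solves the Gauss--Codazzi equations, which are hyperbolic for $\kappa<0$. The small parameter method produces immersions of geodesic discs and of various unbounded domains; see Poznyak--Shikin \cite{ps} and Tunitsky \cite{tunitsky}. Hong \cite{hong} immersed complete simply connected surfaces for which $r^{2+\delta}|\kappa|$ is eventually non-increasing for some $\delta>0$, under bounds on the angular derivatives of $\log|\kappa|$. Here $r$ is the distance from a point. Cao--Han--Huang--Wang \cite{chhw} relaxed the decay to the finiteness of the total curvature, with conditions on the oscillation of $\kappa$. These theorems do not exclude self-intersections.

In between lies the class $C^{1,1}$, in which the second fundamental form is a locally bounded weak solution of the Gauss--Codazzi equations. Chen--Slemrod--Wang \cite{csw} proposed to find such solutions by compensated compactness. Methods from balance laws were then applied by Christoforou \cite{christoforou}, Cao--Huang--Wang \cite{chw1,chw2} and Christoforou--Slemrod \cite{cs} to metrics of special form or of decaying curvature. Our starting point is the paper \cite{li20} of Li, which uses invariant regions to study horodiscs in $\HH^2$, helicoid-type metrics and generalised Enneper metrics. Recently Li \cite{li26} obtained $W^{2,p}$ immersions of bounded rectangles for metrics $B^2\dd x^2+\dd y^2$ with $\p_y(B^2\sqrt{-\kappa})\geq0$, and of strips of finite width when $B$ is independent of $x$.

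Surfaces of class $C^{1,1}$ can also be assembled from smooth pieces, joined along asymptotic curves that meet at branch points such as monkey saddles. Branch points occur in Rozendorn's examples of weakly irregular complete surfaces with $\kappa\leq-1$, whose metric is not prescribed (see \cite{rozendorn}). Gemmer--Venkataramani \cite{gv} glued sectors of Amsler's surface \cite{amsler} along straight lines. The repeated insertion of branch points was developed by Gemmer--Sharon--Shearman--Venkataramani \cite{gssv} and by Shearman--Venkataramani \cite{sv}, who studied large hyperbolic discs. For variable curvature, see the discrete scheme of Parkinson--Venkataramani \cite{pv} and the local existence theorem of Derfner--Kupferman--Maor \cite{dkm}. We take the idea of gluing along asymptotic curves from these works.

None of these works gives a $C^{1,1}$ isometric embedding of $\HH^2$, or a global existence theorem in $C^{1,1}$ for a general class of metrics whose curvature does not decay. The present paper provides both. Let $(\M,g)$ be complete and simply connected with $\kappa<0$, and write $g=B(x,y)^2\dd x^2+\dd y^2$ in geodesic polar coordinates, so that $y=r$. Our main result, Theorem \ref{thm: main}, is that \emph{$(\M,g)$ admits a proper $C^{1,1}$ isometric embedding into $\R^3$ whenever}
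\begin{equation}\label{condition}
\p_y\big(B^2\sqrt{-\kappa}\,\big)>0\qquad\text{for }y>0,
\end{equation}
or equivalently $\operatorname{div}(|\kappa|^{1/4}\na r)>0$. This is the strict form of the condition in \cite{li26}. It holds on $\HH^2$, and more generally if $r^4|\kappa|$ is non-decreasing along the rays. It thus gives an answer to Yau's question in the class $C^{1,1}$, and this answer includes surfaces which by Hilbert and Efimov cannot even be immersed in the class $C^2$. If immersions suffice, the monotonicity is needed only far away from a fixed geodesic, along the geodesics normal to it (Theorem \ref{thm: infinity}).

Throughout, metrics are $C^\infty$. A map is of class $C^{1,1}$ if its derivative is \emph{locally} Lipschitz; we claim no bound on the principal curvatures at infinity.

Condition \eqref{condition} enters the proof as follows. Suppose that the surface has been built up to a zigzag of asymptotic arcs. We cut the region beyond it into narrow channels along radial geodesics, and we send these geodesics to straight lines. An asymptotic curve running beside a straight line stays at a distance from it which is, to first order, proportional to $|\kappa|^{-1/4}$. The width of the channel is proportional to $B$, and by \eqref{condition} it grows faster. Hence a gap opens, and we fill it with a wedge issuing from a new vertex. When the width of the channel tends to zero, the rescaled problem no longer depends on the slope or the curvature of the zigzag. The surface therefore advances by a distance that depends on the metric alone, however strongly it is already bent.

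The paper is organised as follows. In \S 2 we rewrite the Gauss--Codazzi equations in terms of asymptotic curves. The extension procedure is carried out in \S 3, and in \S 4 we show that it can avoid self-intersections. In \S\S 5--7 these tools are applied, in turn, to surfaces satisfying \eqref{condition}, to hyperbolic annuli, and to metrics controlled only at infinity. Some concluding remarks are collected in \S 8.

\section{The PDEs}

The material in this section is classical; \emph{cf.} Darboux \cite{darboux} and Han--Hong \cite{hh}. We include the short derivations, since signs matter later.

\subsection{Gauss--Codazzi equations and asymptotic arcs}
Let $(\M,g)$ be an oriented surface with $\kappa<0$. Write $\gamma:=\sqrt{-\kappa}$, and let $J$ be the rotation by $\pi/2$ in $T\M$. The shape operator $S$ of a smooth isometric immersion $f$ with positive unit normal $\nu$ is defined by $\dd\nu=-\dd f\circ S$. It is self-adjoint and satisfies
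\begin{equation}\label{GC}
\det S=-\gamma^2,\qquad(\na_ZS)W=(\na_WS)Z\quad\text{for all }Z,W.
\end{equation}
Conversely, by the fundamental theorem of surface theory, a smooth self-adjoint solution of Eq.\,\eqref{GC} on a simply connected open set, or on an embedded closed rectangle, is the shape operator of a smooth isometric immersion. The value of $f$ and the linear isometry $\dd f$ may be prescribed at one point.

A regular arc with tangent vector $Z$ is \emph{asymptotic} if $g(SZ,Z)=0$. Then $SZ$ is a multiple of $JZ$, and $\det S=-\gamma^2$ forces
\[
SZ=\sigma\gamma JZ,\qquad\sigma\in\{+1,-1\}.
\]
The sign $\sigma$ is constant along the arc and independent of the parametrisation. We call it the \emph{type} of the arc.

We shall work in positively oriented geodesic coordinates $(x,y)$, in which
\begin{equation}\label{metric}
g=B(x,y)^2\dd x^2+\dd y^2,\qquad B_{yy}=\gamma^2B.
\end{equation}
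Set $X:=f_x/B$ and $Y:=f_y$, so that $\nu=X\times Y$. Along an asymptotic arc $(x(s),y(s))$ of type $\sigma$, the Gauss--Weingarten equations read
\begin{equation}\label{frame}
\begin{aligned}
\dot f&=B\dot x\,X+\dot y\,Y,&\qquad \dot X&=-B_y\dot x\,Y-\sigma\gamma\dot y\,\nu,\\
\dot Y&=\dot x\,(B_yX+\sigma\gamma B\nu),&\dot\nu&=\sigma\gamma\,(\dot y\,X-B\dot x\,Y).
\end{aligned}
\end{equation}
The coefficients of this linear ODE depend only on the metric, the arc and its type. In particular, the mean curvature does not appear. By uniqueness we obtain:

\begin{lemma}\label{lem: glue}
Suppose that an arc is asymptotic, and of the same type, for two isometric immersions, each smooth up to the boundary of its domain. If the immersions and their differentials agree at one point of the arc, then they agree along the whole arc.
\end{lemma}

\subsection{Asymptotic nets and Riemann invariants}
As in \cite{chw2,li20}, we use the normalised Christoffel symbols
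\[
\tg^i_{jk}:=\Gamma^i_{jk}+\frac{\delta^i_j\,\p_k\gamma+\delta^i_k\,\p_j\gamma}{2\gamma}.
\]
For the metric \eqref{metric}, with $\p_1=\p_x$ and $\p_2=\p_y$, the three that matter are
\begin{equation}\label{beta}
\tg^1_{22}=0,\qquad\tg^2_{22}=\frac{\gamma_y}{\gamma},\qquad
\beta:=\tg^1_{12}=\frac{B_y}{B}+\frac{\kappa_y}{4\kappa}=\frac12\,\p_y\log(B^2\gamma).
\end{equation}
Thus \eqref{condition} says that $\beta>0$.

For a map $P=P(u,v)$ into $\M$, consider Darboux's equation
\begin{equation}\label{net}
\na_u(\gamma P_v)+\na_v(\gamma P_u)=0.
\end{equation}
After division by $2\gamma$, it becomes the semilinear system $\mathcal E^i:=P^i_{uv}+\tg^i_{jk}P^j_uP^k_v=0$, $i=1,2$.

\begin{lemma}\label{lem: net}
Let $P$ be a smooth embedding of a closed rectangle into $\M$ which solves Eq.\,\eqref{net}, and let $\sigma=\pm1$. Then the image of $P$ has a smooth isometric immersion into $\R^3$ for which the $u$-lines are asymptotic of type $\sigma$ and the $v$-lines are asymptotic of type $-\sigma$.
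\end{lemma}

\begin{proof}
Define $SP_u:=\sigma\gamma JP_u$ and $SP_v:=-\sigma\gamma JP_v$. As $J$ is skew, $g(SP_u,P_v)=g(P_u,SP_v)$, so $S$ is self-adjoint. Since $J^{-1}S$ has eigenvalues $\pm\gamma$, we have $\det S=-\gamma^2$. The Codazzi equation is $\na_u(SP_v)=\na_v(SP_u)$. This is Eq.\,\eqref{net}, because $J$ is parallel.
\end{proof}

One may instead take as unknowns the slopes $w=x_u/y_u$ and $z=x_v/y_v$, which are the Riemann invariants. They satisfy the Rozhdestvenski\u{\i}--Poznyak system
\begin{equation}\label{RP}
w_y+zw_x=\source(w,z),\qquad z_y+wz_x=\source(z,w),
\end{equation}
where
\[
\source(w,z):=\frac{\gamma_y}{\gamma}w-\beta(w+z)-\tg^1_{11}wz+\tg^2_{12}w(w+z)+\tg^2_{11}w^2z.
\]

\begin{lemma}\label{lem: RP}
A smooth solution of Eq.\,\eqref{RP} with $w>z$ on a simply connected open set yields a smooth isometric immersion of that set with asymptotic directions $w\p_x+\p_y$ and $z\p_x+\p_y$.
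\end{lemma}

\begin{proof}
Let $S$ act as $\gamma J$ on the first direction and as $-\gamma J$ on the second. In local coordinates $(u,v)$ along the two line fields,
\[
w_y+zw_x=\frac{w_v}{y_v}=\frac{x_{uv}-wy_{uv}}{y_uy_v}=\source(w,z)+\frac{\mathcal E^1-w\mathcal E^2}{y_uy_v},
\]
and likewise for $z$. Hence $\mathcal E^1=w\mathcal E^2=z\mathcal E^2$, so that $\mathcal E^1=\mathcal E^2=0$. As in Lemma \ref{lem: net}, $S$ solves Eq.\,\eqref{GC}.
\end{proof}

In particular, by solving a local Cauchy problem for Eq.\,\eqref{RP}, one finds a smooth isometric immersion of a neighbourhood of any given point.

\subsection{A lemma on the Goursat problem}
On a rectangle $R=[u_0,u_1]\times[0,v_1]$, consider
\begin{equation}\label{goursat}
Z_{uv}=\Phi(\lambda,Z,Z_u,Z_v),\qquad Z(u,0)=\phi_\lambda(u),\qquad Z(u_0,v)=\psi_\lambda(v).
\end{equation}
Here $Z$ is vector-valued, $\lambda$ is a finite-dimensional parameter, and $\Phi$ is smooth on an open set. The data are smooth, satisfy $\phi_\lambda(u_0)=\psi_\lambda(0)$, and depend continuously on $\lambda$ in the $C^2$ norm.

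\begin{lemma}\label{lem: goursat}
If Eq.\,\eqref{goursat} has a smooth solution on $R$ for $\lambda=\lambda_0$, then this solution belongs to a family of smooth solutions on $R$, defined for all $\lambda$ near $\lambda_0$ and continuous in $\lambda$ with values in $C^2(R)$.
\end{lemma}

\begin{proof}
Write the problem as $Z=\phi_\lambda(u)+\psi_\lambda(v)-\psi_\lambda(0)+\int_{u_0}^u\int_0^v\Phi$ in the space $C^2(R)$. Its linearisation at the given solution is $\mathrm{Id}-\mathcal V$, where $\mathcal VW=\int_{u_0}^u\int_0^v(A_0W+A_1W_u+A_2W_v)$ with smooth matrices $A_i$. For $0<\mu<1<\Lambda$, use the equivalent norm
\[
\|W\|:=\sum_{|\alpha|\leq2}\mu^{|\alpha|}\max_R\,e^{-\Lambda(u+v)}|\p^\alpha W|.
\]
The mixed derivative of $\mathcal VW$ contributes at most $C\mu\|W\|$ to $\|\mathcal VW\|$. Every other term retains an integration and contributes at most $C(\mu)\Lambda^{-1}\|W\|$. Taking first $\mu$ small and then $\Lambda$ large, we get $\|\mathcal V\|<1$, and the implicit function theorem applies.

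To see that the solutions are smooth, suppose $Z\in C^k$ with $k\geq2$. Then $Z_{uv}\in C^{k-1}$, so both $Z$ and $Z_v$ have $k$ continuous derivatives in $u$. Eq.\,\eqref{goursat} is an ODE in $v$ for $Z_u$, with $u$ as a parameter, and hence $Z_u$ also has $k$ continuous derivatives in $u$. Thus $Z_u\in C^k$. In the same way $Z_v\in C^k$.
\end{proof}

\section{Extension across Asymptotic Fronts}

In this section $I$ is a compact interval or the circle $\Sone=\R/2\pi\mathbb Z$. The metric has the form \eqref{metric}, with $\kappa<0$, on a neighbourhood of the regions $\{x\in I,\ y\geq h(x)\}$ to be considered.

\begin{definition}\label{def: front}
Let a closed domain $D\subset\M$ be a locally finite union of closed domains, called pieces, with piecewise smooth boundaries and disjoint interiors. A map $f:D\to\R^3$ is a \emph{piecewise smooth isometric immersion} if on each piece it is an isometric immersion, smooth up to the boundary, and if the differentials on different pieces agree at common points.

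A continuous function $h:I\to\R$ is a \emph{front} of $f$ if the following two conditions hold.
\begin{enumerate}
\item $D$ contains the graph of $h$ and the points just below it, but no point above it.
\item $I$ is a finite union of closed intervals, over each of which $h$ is smooth and its graph is an asymptotic arc of one of the pieces.
\end{enumerate}
\end{definition}

A piecewise smooth isometric immersion is of class $C^{1,1}$ in the interior of $D$. Indeed, $f$ and $\dd f$ are continuous, and they have locally bounded derivatives outside a locally finite union of smooth arcs. In a small coordinate disc, almost every line of a given direction meets these arcs in finitely many points, and it suffices to integrate along such lines.

\subsection{Thin cells}
The next lemma is the heart of the construction. What matters is the order of the quantifiers: the height $\delta_0$ is fixed before the function $h$ is given.

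\begin{lemma}\label{lem: cell}
Let $\K$ be a compact set on which $\beta>0$. There is $\delta_0(\K)\in(0,1]$ with the following property. Let $0<\delta\leq\delta_0(\K)$, and let $h$ be a smooth function on a compact interval $I'$ with graph in $\K$. Then there are $\e_0,C>0$ such that, whenever $a,a+\e\in I'$ and $0<|\e|\leq\e_0$, there is a continuous injective map $P:[-1,\delta]\times[0,\delta]\to\M$ satisfying \textup{(a)--(d)} below.
\begin{enumerate}
\item[(a)] On each of $R_-:=[-1,0]\times[0,\delta]$ and $R_+:=[0,\delta]^2$, the map $P$ is a smooth embedding and solves Eq.\,\eqref{net}.
\item[(b)] $P$ maps $[-1,0]\times\{0\}$ onto the graph of $h$ over the interval $I_\e$ with endpoints $a$ and $a+\e$. For $u,v\in[0,\delta]$,
\[
P(-1,v)=\big(a,\,h(a)+v\big),\qquad P(u,0)=\big(a+\e,\,h(a+\e)+u\big).
\]
\item[(c)] The image of $P$ is $\{x\in I_\e,\ h(x)\leq y\leq\wh h(x)\}$, where $\wh h$ is continuous, equals $h+\delta$ at both endpoints, and satisfies $h+\delta/4\leq\wh h\leq h+4\delta$. The graph of $\wh h$ consists of three smooth graphs, the images of $[-1,0]\times\{\delta\}$, $[0,\delta]\times\{\delta\}$ and $\{\delta\}\times[0,\delta]$.
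\item[(d)] Each point $(x,y)$ of the image is joined to $(x,h(x))$ by a path of finitely many coordinate arcs of $P$, along which $\int|\dd x|\leq C|\e|$ and $\int|\dd y|\leq3\delta+C|\e|$.
\end{enumerate}
\end{lemma}

We call $P(R_-)$ the \emph{ribbon}, $P(R_+)$ the \emph{wedge}, and their union the \emph{cell}; see Fig.\,\ref{fig: cell}. Both signs of $\e$ are allowed.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[xscale=1.5,yscale=1]
\filldraw[fill=black!6] (0,0)--(3,0.3)--(1.5,2.25)--(0,2)--cycle;
\filldraw[fill=black!18] (3,0.3)--(3,2.3)--(2.1,4.2)--(1.5,2.25)--cycle;
\draw[very thick] (0,2)--(0,0)--(3,0.3)--(3,2.3);
\node at (0.95,1.1) {\small ribbon};
\node at (2.3,2.3) {\small wedge};
\node[left] at (0,1) {$-\sigma$};
\node[right] at (3,1.3) {$\sigma$};
\node[below] at (1.5,0.12) {$\sigma$};
\node[above] at (0.75,2.15) {$\sigma$};
\node[left] at (1.8,3.3) {$\sigma$};
\node[right] at (2.55,3.3) {$-\sigma$};
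\node[below] at (0,0) {\small $x=a$};
\node[below] at (3,0.2) {\small $x=a+\e$};
\end{tikzpicture}
\caption{A cell, stretched horizontally, with the types of its edges.}
\label{fig: cell}
\end{figure}

\begin{proof}
\textbf{Step 1: Rescaling.} We look for $P$ in the form $(a+\e\xi,y)$. By Eq.\,\eqref{beta}, Eq.\,\eqref{net} becomes
\begin{equation}\label{rescaled}
\begin{aligned}
\xi_{uv}&=-\beta\,(\xi_uy_v+\xi_vy_u)-\e\,\tg^1_{11}\,\xi_u\xi_v,\\
y_{uv}&=-\frac{\gamma_y}{\gamma}\,y_uy_v-\e\,\tg^2_{12}\,(\xi_uy_v+\xi_vy_u)-\e^2\,\tg^2_{11}\,\xi_u\xi_v,
\end{aligned}
\end{equation}
with coefficients evaluated at $(a+\e\xi,y)$. No negative power of $\e$ occurs, because $\tg^1_{22}=0$. Extend $h$ smoothly beyond $I'$. We first solve on $R_-$ with the data
\begin{equation}\label{data minus}
(\xi,y)(-1,v)=\big(0,\,h(a)+v\big),\qquad(\xi,y)(u,0)=\big(1+u,\,h(a+\e(1+u))\big).
\end{equation}
We then solve on $R_+$, using the values just found on $\{u=0\}$ together with
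\begin{equation}\label{data plus}
(\xi,y)(u,0)=\big(1,\,h(a+\e)+u\big).
\end{equation}
These data give (b).

\smallskip
\textbf{Step 2: The problem for $\e=0$.} This problem involves $h$ only through the point $(a,b):=(a,h(a))\in\K$. On $R_-$ it is solved by
\[
y=b+v,\qquad\xi=(1+u)\rho(v),\qquad\rho(v):=\exp\Big(-\int_0^v\beta(a,b+s)\,\dd s\Big).
\]
Therefore
\begin{equation}\label{signs minus}
\xi_u>0,\qquad\tfrac12<y_v<2,\qquad\xi_uy_v-\xi_vy_u>0\qquad\text{on }R_-.
\end{equation}

On $R_+$, put $\tau(y):=\int_b^y\gamma(a,s)\,\dd s$. The second equation in \eqref{rescaled} says that $\tau(y)_{uv}=0$, so that
\[
\tau\big(y(u,v)\big)=\tau(b+u)+\tau(b+v).
\]
This defines $y$ on a square $[0,\delta_1]^2$, with $\delta_1>0$ depending only on $\K$ and $g$. The first equation is then a linear Goursat problem for $\xi$, with $\xi(u,0)=1$ and $\xi(0,v)=\rho(v)$, and it is solvable on the same square. The functions $\xi,y$ and their $(u,v)$-derivatives of order at most two are continuous in $(a,b,u,v)$. At $u=v=0$ we have
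\[
y_u=y_v=1,\qquad\xi_u=0,\qquad\xi_v=-\beta(a,b)<0,\qquad\xi_{uv}=\beta(a,b)^2>0.
\]
By compactness there is $\delta_0(\K)\in(0,1]$ such that, for all $(a,b)\in\K$ and $\delta\leq\delta_0(\K)$,
\begin{equation}\label{signs plus}
y_u>0,\qquad\tfrac12<y_v<2,\qquad\xi_v<0,\qquad\xi_{uv}>0\qquad\text{on }R_+.
\end{equation}

\smallskip
\textbf{Step 3: Perturbation.} Now fix $\delta$ and $h$. Apply Lemma \ref{lem: goursat} with $\lambda=(a,\e)$, first on $R_-$ and then on $R_+$, near each point of the compact set $I'\times\{0\}$. We obtain $\e_0>0$ such that, for $a\in I'$ and $|\e|\leq\e_0$, the problem \eqref{rescaled}--\eqref{data plus} has a solution which is smooth on each rectangle, is uniformly bounded in $C^2(R_\pm)$, and still satisfies the strict inequalities \eqref{signs minus} and \eqref{signs plus}.

On $R_+$ we have $\xi_u(u,0)=0$ exactly, by Eq.\,\eqref{data plus}. As $\xi_{uv}>0$, it follows that $\xi_u>0$ for $v>0$. Together with $\xi_v<0$ and $y_u,y_v>0$, this gives $\xi_uy_v-\xi_vy_u>0$ on all of $R_+$. Hence, for $\e\neq0$, the map $P$ is an immersion on both closed rectangles.

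\smallskip
\textbf{Step 4: Injectivity.} The function $\ell(v):=\xi(\delta,v)$ decreases strictly from $\ell(0)=1$. For $v>0$, the map $u\mapsto\xi(u,v)$ is an increasing homeomorphism of $[-1,\delta]$ onto $[0,\ell(v)]$. Thus $0\leq\xi\leq1$, and the level set $\{\xi=1\}$ is the edge $[0,\delta]\times\{0\}$, on which $P$ is injective.

For $0\leq s<1$, the level set $\{\xi=s\}$ is the graph of a function $u=u_s(v)$ over the interval $\{v\in[0,\delta]:\ell(v)\geq s\}$, with $u_s(0)=s-1$. This function is continuous, since its graph is compact. It vanishes at most once, since $\xi_v<0$ on $\{u=0\}$. Elsewhere
\[
\frac{\dd}{\dd v}\,y\big(u_s(v),v\big)=\frac{\xi_uy_v-\xi_vy_u}{\xi_u}>0.
\]
So $P$ maps each level set of $\xi$ homeomorphically onto a vertical segment, which starts on the graph of $h$ and ends on the image of $\{v=\delta\}\cup\{u=\delta\}$. Hence $P$ is injective, and (a) follows. The three upper edges are smooth graphs over the $x$-axis, because $\xi_u>0$ on $\{v=\delta\}$ and $\xi_v<0$ on $\{u=\delta\}$. This proves (c), except for the bounds on $\wh h$.

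\smallskip
\textbf{Step 5: Estimates.} Let $(x,y)=P(u,v)$. Starting from $(x,h(x))$, follow the line $\{v=0\}$ to $P(u,0)$, and then follow the $v$-line to $P(u,v)$. The variation of $x$ is at most $C|\e|$, as $\xi$ has bounded derivatives. The variation of $y$ is at most $C|\e|$ on the graph of $h$, at most $\delta$ on the vertical side, and at most $2\delta$ on the $v$-line. This proves (d), and it shows that $\wh h\leq h+3\delta+C|\e|$. From $y_v>1/2$ and the data on $\{v=0\}$ we also get $\wh h\geq h+\delta/2-C|\e|$. It remains to decrease $\e_0$ so that $C\e_0\leq\delta/4$.
\end{proof}

\subsection{Adding a layer}
The two vertical sides of a cell have opposite types. Cells can therefore be placed side by side if the types of the vertical segments alternate.

\begin{proposition}\label{prop: layer}
Let $\K$ be a compact set on which $\beta>0$, and let $0<\delta\leq\delta_0(\K)$. Let $f:D\to\R^3$ be a piecewise smooth isometric immersion with a front $h:I\to\R$ such that $\{h\leq y\leq h+4\delta\}\subset\K$. Then, for every $\theta>0$, the map $f$ extends to a piecewise smooth isometric immersion of $\wh D=D\cup\{h\leq y\leq\wh h\}$ with a front $\wh h$, such that
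\begin{equation}\label{advance}
h+\delta/4\leq\wh h\leq h+4\delta
\end{equation}
and, for $h(x)\leq y\leq\wh h(x)$,
\begin{equation}\label{frame estimate}
|Y(x,y)-Y(x,h(x))|\leq\theta,\qquad|X(x,y)-X(x,h(x))|\leq4\delta\max_\K\gamma.
\end{equation}
If $I$ is an interval, the two vertical sides of the added layer are asymptotic of type $+1$.
\end{proposition}

\begin{proof}
Divide $I$ into an even number of short intervals, including among the division points the endpoints of all the smooth arcs of the front. Label the division points alternately by $+1$ and $-1$. If $I$ is an interval, we do this so that both its endpoints are labelled $+1$.

Over each short interval the front is a smooth asymptotic arc of some type $\sigma$. Let $a$ be the endpoint labelled $-\sigma$, and let $a+\e$ be the other endpoint. The front has only finitely many smooth arcs, so Lemma \ref{lem: cell} applies to all the intervals, with a common constant $C$, once the division is fine enough. By (b) and (c), neighbouring cells meet exactly in a common vertical side of length $\delta$. The cells fill a region $\{h\leq y\leq\wh h\}$, where $\wh h$ is continuous and satisfies \eqref{advance}.

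By Lemma \ref{lem: net}, we can immerse each ribbon and each wedge so that the $u$-lines have type $\sigma$. Position the ribbon so that its immersion and its differential agree with $f$ and $\dd f$ at $(a,h(a))$. By Lemma \ref{lem: glue} they then agree along the whole base. Position the wedge in the same way at $(a+\e,h(a+\e))$. It then matches the ribbon along their common $v$-line. Finally, in every cell the type of a vertical side equals the label of its foot. Two neighbouring cells match at this foot, since both match $f$ there, and so they match along their common side. We have obtained a piecewise smooth isometric immersion of $\wh D$, and $\wh h$ is a front by (c).

To prove \eqref{frame estimate}, integrate Eq.\,\eqref{frame} along the path in (d). It consists of asymptotic arcs in $\K$, on which
\[
|\dot Y|\leq(|B_y|+\gamma B)|\dot x|,\qquad|\dot X|\leq|B_y||\dot x|+\gamma|\dot y|.
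\]
So $Y$ changes by at most $C'|\e|$ and $X$ by at most $3\delta\max_\K\gamma+C'|\e|$, where $C'$ does not depend on the division. A sufficiently fine division gives \eqref{frame estimate}.
\end{proof}

\subsection{The fronts go to infinity}
We now iterate Proposition \ref{prop: layer}.

\begin{proposition}\label{prop: extension}
Let $f:D\to\R^3$ be a piecewise smooth isometric immersion with a front $h:I\to\R$, and suppose that $\beta>0$ on $\Omega:=\{x\in I,\ y\geq h(x)\}$. Then $f$ extends to a piecewise smooth isometric immersion of $D\cup\Omega$. If $I$ is an interval, the two vertical sides of $\Omega$ consist of asymptotic arcs of type $+1$.
\end{proposition}

\begin{proof}
For integers $j\geq\max h$, let $\K_j:=\Omega\cap\{y\leq j+4\}$. Put $h_0:=h$. Given an extension with front $h_n$, set
\[
j_n:=\lceil\max h_n\rceil,\qquad\delta_n:=\delta_0(\K_{j_n}),
\]
and apply Proposition \ref{prop: layer} with $\K_{j_n}$ and $\delta_n$ to get an extension with front $h_{n+1}$.

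Suppose that $\sum_n\delta_n<\infty$. By the upper bound in \eqref{advance}, the integers $j_n$ are then bounded. So $\delta_n$ takes only finitely many positive values, which is absurd. Hence $\sum_n\delta_n=\infty$, and $h_n\to\infty$ uniformly by the lower bound in \eqref{advance}. Every compact set meets only finitely many layers, and the union of the extensions is the required map.
\end{proof}

\section{Absence of Self-intersections}

In this section $I=\Sone$. The surface $\M$ is either the half-cylinder $\Sone\times[0,\infty)$, or a plane with geodesic polar coordinates $(x,y)$, in which case $\{y=0\}$ is a single point. We consider piecewise smooth isometric immersions $f$ of compact domains $D=\{y\leq h(x)\}$, where $h>0$ is a front.

\subsection{The ruled continuation}
To make sure that there is room for all later layers, we prolong the curves $f(x,\cdot)$ by their tangent half-lines. Set $V(x):=Y(x,h(x))$, and define $F:\M\to\R^3$ by
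\begin{equation}\label{ruled}
F(x,y):=\begin{cases}f(x,y)&\text{if }y\leq h(x),\\ f(x,h(x))+(y-h(x))\,V(x)&\text{if }y\geq h(x).\end{cases}
\end{equation}
We say that $f$ is \emph{admissible} if both $F:\M\to\R^3$ and $V:\Sone\to\mathbb S^2$ are injective.

Since the front is asymptotic, Eq.\,\eqref{frame} gives, for all but finitely many $x$ and for $y\geq h(x)$,
\begin{equation}\label{ruled derivatives}
V'=B_yX\pm\gamma B\nu,\qquad F_x=BX+(y-h(x))\,V',\qquad F_y=V.
\end{equation}
Here $B,B_y,\gamma,X,\nu$ are evaluated at $(x,h(x))$. The slope $h'$, which we cannot control, does not appear. On the front these derivatives of $F$ coincide with $f_x=BX$ and $f_y=Y$. Thus, for $y>0$, the map $F$ is locally Lipschitz, and it is $C^1$ outside finitely many vertical lines.

\begin{lemma}\label{lem: cone}
Let $e,e'\in\R^3$ be orthogonal unit vectors, let $0<c<1$, and set $\cone:=\{q\in\R^3:q\cdot e>c|q|\}$. Let $U=I'\times(y_0,\infty)$, where $I'\subsetneq\Sone$ is an open arc and $y_0\geq0$. Assume that
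\begin{enumerate}
\item $X\in\cone$ on $U\cap D$ and on the graph of $h$ over $I'$;
\item $V'\in\cone$ at all but finitely many points of $I'$;
\item $|F_y-e'|\leq c/2$ on $U$.
\end{enumerate}
Then $F$ is injective on $U$, and $V$ is injective on $I'$.
\end{lemma}

\begin{proof}
The set $\cone$ is a convex cone which does not contain $0$. By Eq.\,\eqref{ruled derivatives}, $F_x\in\cone$ on $U$ for all but finitely many $x$. Integrating, we find that for $x<x'$ in $I'$ and $y>y_0$,
\[
V(x')-V(x)\in\cone,\qquad F(x',y)-F(x,y)\in\cone.
\]
In particular $V$ is injective on $I'$. Suppose that $F(x,y)=F(x',y')$ for two points of $U$ with $x\leq x'$. By (3),
\[
F(x',y)-F(x,y)=F(x',y)-F(x',y')=(y-y')\,q,\qquad\text{where }|q-e'|\leq c/2.
\]
We have $|q|\geq1/2$ and $|q\cdot e|\leq c/2\leq c|q|$, so no multiple of $q$ lies in $\cone$. Hence $x=x'$, and then $y=y'$.
\end{proof}

\subsection{Propagation of admissibility}
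Once again, the point is that the thickness of a layer can be chosen in terms of the metric alone. Only the width of its cells depends on the surface already built.

\begin{proposition}\label{prop: embedding}
Let $f$ be admissible with front $h$, and suppose that $\beta>0$ and $B_y>0$ on $\{y\geq h(x)\}$. Then, for every $\theta_*\in(0,1)$, the map $f$ extends to a proper, piecewise smooth isometric embedding $f_\infty:\M\to\R^3$ with $|\p_yf_\infty-F_y|\leq\theta_*$.
\end{proposition}

\begin{proof}
\textbf{Step 1: The thickness of a layer.} For a compact set $\K$ on which $\beta>0$ and $B_y>0$, choose $c=c(\K)\in(0,1/3]$, and then decrease $\delta_0(\K)$, so that
\begin{equation}\label{choice of c}
B_y\geq3c\sqrt{B_y^2+\gamma^2B^2}\quad\text{on }\K,\qquad4\delta_0(\K)\max_\K\gamma\leq\frac c2.
\end{equation}
We claim that if the map $f$ in Proposition \ref{prop: layer} is admissible, then so is its extension, provided that $\theta$ is small enough in terms of $f$ and $\K$. Denote by $\wh F$ and $\wh V$ the maps associated with the extension. By Eq.\,\eqref{frame estimate} and an integration in $y$,
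\begin{equation}\label{closeness}
|\wh V-V|\leq\theta,\qquad|\wh F_y-F_y|\leq\theta,\qquad|\wh F-F|\leq\theta y.
\end{equation}

\smallskip
\textbf{Step 2: Nearby rays.} For $x_*\in\Sone$ and $0<\eta<\min\{1,\min h\}$, put
\[
I(x_*):=\{x:|x-x_*|<\eta\},\qquad U(x_*):=I(x_*)\times\big(h(x_*)-\eta,\infty\big).
\]
Let $e$ and $e'$ be the values of $X$ and $Y$ at $(x_*,h(x_*))$. By uniform continuity we can fix $\eta$, independent of $x_*$ and $\theta$, such that $|X-e|\leq c/4$ and $|Y-e'|\leq c/4$ on $U(x_*)\cap D$ and on the graph of $h$ over $I(x_*)$.

Let $\theta\leq c/4$. By Eqs.\,\eqref{frame estimate} and \eqref{choice of c}, the frame of the extension satisfies
\[
|X-e|\leq c,\qquad|Y-e'|\leq c/2
\]
on $U(x_*)\cap\wh D$ and on the graph of $\wh h$ over $I(x_*)$. At these points $X\cdot e\geq1-c>c$. Moreover, Eq.\,\eqref{ruled derivatives} for the new front and Eq.\,\eqref{choice of c} give
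\[
\wh V'\cdot e\geq\wh V'\cdot X-c\,|\wh V'|=B_y-c\,|\wh V'|\geq2c\,|\wh V'|>0.
\]
By Lemma \ref{lem: cone}, $\wh F$ is injective on each $U(x_*)$, and $\wh V$ is injective on each $I(x_*)$.

\smallskip
\textbf{Step 3: Distant points.} We show that there is $m>0$, depending only on $f$ and $\eta$, such that
\begin{equation}\label{far}
|F(p)-F(p')|\geq m\,(y+y')\quad\text{whenever }p=(x,y),\ y\geq h(x),\ p'=(x',y')\notin U(x).
\end{equation}
Otherwise there are such pairs $p_n,p_n'$ with $|F(p_n)-F(p'_n)|/(y_n+y_n')\to0$. Passing to a subsequence, we may assume that $x_n\to x$ and $x_n'\to x'$, and that one of the following two cases occurs.

In the first case $p_n$ and $p_n'$ converge. The limits have the same image under $F$, so they coincide. Then $p_n'\in U(x_n)$ for large $n$, a contradiction.

In the second case $y_n+y_n'\to\infty$ and $y_n/(y_n+y_n')\to t\in[0,1]$. Since $F(x,y)-yV(x)$ is bounded, we get $tV(x)=(1-t)V(x')$. As $V$ is injective and has unit length, $t=1/2$ and $x=x'$. So $y_n'\to\infty$, and again $p_n'\in U(x_n)$ for large $n$. This proves \eqref{far}.

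After decreasing $m$, we also have $|V(x)-V(x')|\geq m$ whenever $x'\notin I(x)$. Now take $\theta<\min\{c/4,m/2\}$. Then $\wh V$ is injective, by Eq.\,\eqref{closeness} and Step 2. Suppose that $\wh F(p)=\wh F(p')$. If both points lie in $D$, then $p=p'$, because $\wh F=F$ there. If, say, $p=(x,y)\notin D$, then Eqs.\,\eqref{closeness} and \eqref{far} force $p'\in U(x)$. Since also $p\in U(x)$, Step 2 gives $p=p'$. The claim is proved.

\smallskip
\textbf{Step 4: Iteration.} Run the construction in the proof of Proposition \ref{prop: extension}, with the numbers $\delta_0(\K_j)$ decreased as in Step 1. At the $n$-th stage, $n\geq0$, choose $\theta_n\leq2^{-n-1}\theta_*$ so small that the extension is admissible. The fronts still tend to infinity, because \eqref{advance} holds for every choice of $\theta_n$.

The resulting piecewise smooth isometric immersion $f_\infty$ is injective, since any two points lie below a common front. Summing \eqref{closeness}, we obtain $|\p_yf_\infty-F_y|\leq\theta_*$ and $|f_\infty-F|\leq\theta_*y$. Hence $|f_\infty|\geq(1-\theta_*)y-C$. Thus $f_\infty$ is a proper injective immersion, and so it is an embedding.
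\end{proof}

\section{Simply Connected Surfaces and the Hyperbolic Plane}

\subsection{The embedding theorem}
Let $(\M,g)$ be complete and simply connected with $\kappa<0$, and let $o\in\M$. By the Cartan--Hadamard theorem, the metric has the form \eqref{metric} in global polar coordinates about $o$, with $B(x,0)=0$ and $B_y(x,0)=1$. Since $B_{yy}=\gamma^2B>0$ for $y>0$, we have $B_y\geq1$. To apply Proposition \ref{prop: embedding} under condition \eqref{condition}, we need only an admissible initial piece. A small asymptotic quadrilateral around $o$ will do.

\begin{theorem}\label{thm: main}
Let $(\M,g)$ be a smooth, complete, simply connected surface with $\kappa<0$. Assume that, in geodesic polar coordinates $g=B^2\dd x^2+\dd y^2$ about some point $o$,
\[
\p_y\big(B^2\sqrt{-\kappa}\,\big)>0\qquad\text{for all }y>0.
\]
Then there is a proper isometric embedding $f:\M\to\R^3$ which is piecewise smooth and of class $C^{1,1}$.

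Moreover, let $\theta\in(0,1)$, and let $f_0$ be any smooth isometric immersion of a neighbourhood of $o$. Then $f$ can be chosen to coincide with $f_0$ near $o$ and to satisfy
\begin{equation}\label{near the plane}
\big|f(\exp_oZ)-f_0(o)-\dd f_0(Z)\big|\leq\theta|Z|\qquad\text{for all }Z\in T_o\M.
\end{equation}
\end{theorem}

\begin{proof}
A map $f_0$ exists by \S 2.2. After a rigid motion, we may assume that $f_0(o)=0$ and that $\dd f_0$ sends the unit vector at $o$ with polar angle $x$ to $\omega(x):=(\cos x,\sin x,0)$.

Choose coordinates $(u,v)$ centred at $o$ whose coordinate lines are the asymptotic curves of $f_0$, and let $D:=\{|u|\leq s,\ |v|\leq s\}$ for a small $s>0$. The smooth vector field $y\p_y$ vanishes at $o$, and its linearisation there is the identity. Therefore
\[
y\p_y=u\p_u+v\p_v+O(u^2+v^2).
\]
For small $s$, this field points strictly outwards along each of the four closed sides of $D$. So every ray from $o$ leaves $D$ exactly once, and it does so transversally. It follows that $D=\{y\leq h(x)\}$, where $h$ is a front of $f_0|_D$ with four arcs and $0<h\leq Cs$.

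We check that $f_0|_D$ is admissible. On $D\setminus\{o\}$ we have
\[
X=\omega'+O(s),\qquad Y=\omega+O(s),\qquad B=O(s),\qquad B_y=1+O(s).
\]
By Eq.\,\eqref{ruled derivatives},
\begin{equation}\label{initial}
V=\omega+O(s),\qquad V'=\omega'+O(s),\qquad F_y=\omega+O(s),\qquad F=y\,\big(\omega+O(s)\big),
\end{equation}
uniformly for $y>0$. In particular $F$ vanishes only at $o$. For small $s$ and any $x_*$, Lemma \ref{lem: cone} applies with $e=\omega'(x_*)$, $e'=\omega(x_*)$, $c=1/2$, $I'=\{|x-x_*|<1/10\}$ and $y_0=0$. On the other hand, if $V(x)=V(x')$, or if $F(x,y)=F(x',y')$ with $y,y'>0$, then $|x-x'|=O(s)$ by \eqref{initial}. Hence $F$ and $V$ are injective when $s$ is small.

Decrease $s$ so that also $|F_y-\omega|\leq\theta/2$, and apply Proposition \ref{prop: embedding} with $\theta_*=\theta/2$. We obtain a proper embedding $f$ with $|f_y-\omega|\leq\theta$. Integration along the rays gives \eqref{near the plane}.
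\end{proof}

\subsection{The hyperbolic plane}
For $\HH^2$ we have $B=\sinh y$ and $\kappa=-1$, so Theorem \ref{thm: main} applies at every point $o$.

\begin{theorem}\label{thm: H2}
The hyperbolic plane admits a proper, piecewise smooth isometric embedding into $\R^3$ of class $C^{1,1}$. Every point of a smooth surface of curvature $-1$ in $\R^3$ has a neighbourhood in that surface which is contained in the image of such an embedding.
\end{theorem}

By the theorems of Hilbert and Efimov, $C^{1,1}$ cannot be replaced by $C^2$ here. Note also that Eq.\,\eqref{near the plane} gives $|f(p)-f(o)|\geq(1-\theta)\operatorname{dist}(o,p)$, so distances from $o$ are almost preserved in $\R^3$.

\subsection{Variable curvature}
Condition \eqref{condition} can often be read off from the curvature alone.

\begin{corollary}\label{cor: curvature}
Let $(\M,g)$ be smooth, complete and simply connected with $\kappa<0$, and let $r$ be the distance from a point. In each of the following cases, $(\M,g)$ admits a proper $C^{1,1}$ isometric embedding into $\R^3$:
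\begin{enumerate}
\item $r^4|\kappa|$ is non-decreasing along the rays from that point;
\item $\kappa\leq-k^2$ and $\p_r\log|\kappa|\geq-4k$, for a constant $k>0$;
\item $g$ is a generalised Enneper metric $(1+x_1^2+x_2^2)^\alpha(\dd x_1^2+\dd x_2^2)$ on $\R^2$, with any $\alpha>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
We use Eq.\,\eqref{beta}, with $y=r$. In case (1) we have $\kappa_y/(4\kappa)\geq-1/y$, while $B_y/B>1/y$ because $B$ is strictly convex in $y$ and vanishes at $y=0$. In case (2), Sturm comparison gives $B_y/B\geq k\coth(ky)>k$. In case (3), put $R^2=x_1^2+x_2^2$. Then $B=R(1+R^2)^{\alpha/2}$ and $\kappa=-2\alpha(1+R^2)^{-2-\alpha}$, so that
\[
B^2\gamma=\sqrt{2\alpha}\,\frac{R^2}{1+R^2}\,(1+R^2)^{\alpha/2}.
\]
This function has positive derivative for $R>0$.
\end{proof}

Cases (1) and (2) impose no upper bound on $|\kappa|$ and no condition on its angular derivatives. Case (1) contains the metrics with $\kappa=-(1+r^2)^{-s}$ for all $s\leq2$. For $s\leq1$ these have no smooth isometric immersion, by \cite{efimov1,efimov2}. Case (2) contains the universal cover of any closed surface whose metric is sufficiently $C^3$-close to a hyperbolic one. The metrics in (3) were considered in \cite{li20} for $\alpha\in[1,10]$, on sectors of the plane.

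\section{Hyperbolic Annuli}

The complete orientable surfaces with $\kappa=-1$ and infinite cyclic fundamental group are the cylinders $\Sone\times\R$ with the metric \eqref{metric}, where
\begin{equation}\label{annuli}
B(y)=L\cosh y\quad(L>0)\qquad\text{or}\qquad B(y)=\tfrac12e^y.
\end{equation}
The part on which $|B'|<1$ is realised by the surface of revolution
\[
f_0(x,y)=\big(B(y)\cos x,\,B(y)\sin x,\,\zeta(y)\big),\qquad\zeta(y):=\int_0^y\sqrt{1-B'(s)^2}\,\dd s.
\]
In the second case this is the pseudosphere. These classical surfaces end in singular circles, where $|B'|=1$. If we cut them along a zigzag before they get there, they can be continued to complete surfaces.

\begin{theorem}\label{thm: annuli}
Every complete hyperbolic annulus \eqref{annuli} admits a proper, piecewise smooth isometric embedding into $\R^3$ of class $C^{1,1}$.
\end{theorem}

\begin{proof}
Fix $0<y_1<y_2$ with $B'(y_2)<1$. The meridians and parallels of $f_0$ are lines of curvature, and the principal curvatures do not vanish. So the asymptotic curves are transversal to the meridians. For a large integer $n$, take an asymptotic arc $y=h(x)$, $0\leq x\leq\pi/n$, with $h(0)=y_1$ and $0<h<y_2$. Extend $h$ to an even function of period $2\pi/n$. By the symmetries of $f_0$, the function $h$ is a front of the restriction of $f_0$ to $\{0\leq y\leq h(x)\}$.

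For this front, $V=(B'\cos x,B'\sin x,\zeta')$, with $B'>0$ and $\zeta'$ evaluated at $h(x)$. Thus $V$ is injective. Each curve $F(x,\cdot)$ lies in the open half-plane with polar angle $x$ bounded by the axis of revolution, and the third component of $F_y$ is at least $\zeta'(y_2)>0$. So $F$ is injective as well.

Since $\beta=B'/B>0$ for $y>0$, we may apply Proposition \ref{prop: embedding} with $\theta_*<\zeta'(y_2)$. It yields a proper embedding of $\{y\geq0\}$ which equals $f_0$ near $\{y=0\}$ and sends $\{y>0\}$ into the open upper half-space. In the first case of \eqref{annuli}, we complete the surface by reflection in the horizontal plane. In the second case, we use $f_0$ on $\{y\leq0\}$, where it is a proper embedding into the lower half-space.
\end{proof}

\section{Metrics Controlled only at Infinity}

If self-intersections are allowed, the metric may be arbitrary on a large set. We now take $(x,y)\in\R^2$ in Eq.\,\eqref{metric}. Every complete simply connected surface with $\kappa<0$ has such global coordinates, in which $y$ is the signed distance from a given complete geodesic; then $B(x,0)=1$ and $B_y(x,0)=0$.

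\subsection{Smooth immersions of expanding strips}
The initial piece is supplied by the small parameter method; \emph{cf.} \cite{ps,tunitsky} and \cite[\S 3]{chhw}. We prove the version that we need.

\begin{lemma}\label{lem: strip}
Let $g$ be a metric of the form \eqref{metric} on $\R^2$ with $\kappa<0$, and let $T:\R\to(0,\infty)$ be smooth. Then Eq.\,\eqref{RP} has a smooth solution on $\{|y|<T(x)+2\}$ such that
\begin{equation}\label{slopes}
-\frac1{1+|T'(x)|}\leq z<0<w\leq\frac1{1+|T'(x)|}.
\end{equation}
\end{lemma}

\begin{proof}
For $j\in\mathbb Z$, put $T_j:=2+\max_{[j-2,j+2]}T$ and
\[
Q_j:=\{(x,y):|y|\leq T_j,\ |x-j|\leq2-|y|/T_j\}.
\]
The interiors of these hexagons cover the given domain. Let $\mu_j>0$ be small numbers, with $\mu_j<1/T_i$ for $|i-j|\leq4$ and $\mu_j\leq1/(1+|T'|)$ on $[j-2,j+2]$. We prescribe $w=-z=\phi(x)>0$ on $\{y=0\}$.

Let $N(y)$ be the maximum of $|w|+|z|+|w_x|+|z_x|$ on the slice of $Q_j$ at height $y$. As long as $N<1/T_j$, the characteristics traced back to $\{y=0\}$ stay in $Q_j$. The source terms and their partial derivatives in $x$ vanish at $w=z=0$. So Eq.\,\eqref{RP} and its $x$-derivative show that $w,z,w_x,z_x$ change along the respective characteristics at a rate at most $C_jN$. By Gr\"onwall's inequality, $N(y)\leq C_j'N(0)$.

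A smooth solution of a diagonal quasilinear system exists locally, is unique in its domain of determinacy, and continues as long as its $C^1$ norm stays bounded (see \cite[Chapter V]{ch} and \cite{hh}). Hence, if $\phi$ is small enough in $C^1([j-2,j+2])$, there is a smooth solution on all of $Q_j$ with $N\leq\mu_j$. These smallness conditions are locally finite in $x$, so a partition of unity provides a smooth $\phi>0$ satisfying all of them. By the choice of the $\mu_j$, each overlap $Q_i\cap Q_j$ is a domain of determinacy for both solutions. The solutions therefore agree on the overlaps.

It remains to check the signs. In $Q_j$, regard $zw_x$, $wz_x$ and the nonlinear source terms as linear in $(w,z)$, with coefficients of size $O(\mu_j)$. Along each vertical line, Eq.\,\eqref{RP} becomes the linear ODE
\[
\p_y\begin{bmatrix}w\\z\end{bmatrix}=\left(\frac{\gamma_y}{\gamma}\begin{bmatrix}1&0\\0&1\end{bmatrix}-\beta\begin{bmatrix}1&1\\1&1\end{bmatrix}+O(\mu_j)\right)\begin{bmatrix}w\\z\end{bmatrix}.
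\]
Consequently
\[
\frac{(w,z)}{\phi(x)}=\frac{\gamma(x,y)}{\gamma(x,0)}\,(1,-1)+O(\mu_j)\qquad\text{on }Q_j,
\]
with a constant depending only on $g$ and $Q_j$. Thus $z<0<w$ if the $\mu_j$ were chosen small enough.
\end{proof}

\subsection{Global immersions}
We cut the strip along two zigzags and extend it in both directions.

\begin{theorem}\label{thm: infinity}
Let $g=B^2\dd x^2+\dd y^2$ be a smooth metric on $\R^2$ with $\kappa<0$. Assume that there is a locally bounded function $T:\R\to(0,\infty)$ such that
\begin{equation}\label{at infinity}
y\,\p_y\big(B^2\sqrt{-\kappa}\,\big)>0\qquad\text{whenever }|y|\geq T(x).
\end{equation}
Then $(\R^2,g)$ admits a piecewise smooth isometric immersion into $\R^3$ of class $C^{1,1}$.
\end{theorem}

\begin{proof}
Increasing $T$, we may assume that it is smooth. Lemmas \ref{lem: strip} and \ref{lem: RP} give a smooth isometric immersion of $\{|y|<T(x)+2\}$ whose asymptotic curves are graphs with slopes $1/w$ and $1/z$. By \eqref{slopes}, the $x$-derivative of $y-T(x)$ is at least $1$ along the first family and at most $-1$ along the second. On $\{T\leq y\leq T+1\}$ these derivatives are bounded, locally in $x$.

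Starting from $(0,T(0))$ and moving in either direction, follow the two families alternately between the curves $y=T(x)$ and $y=T(x)+1$. This produces the graph of a continuous function $h_+:\R\to\R$ with $T\leq h_+\leq T+1$, made of a locally finite family of asymptotic arcs. In the same way we obtain $h_-$ with $-T-1\leq h_-\leq-T$. Restrict the immersion to $D:=\{h_-\leq y\leq h_+\}$.

Since $\beta>0$ on $\{y\geq h_+\}$, Proposition \ref{prop: extension} extends the immersion to each half-strip $\{j\leq x\leq j+1,\ y\geq h_+(x)\}$, $j\in\mathbb Z$. Two neighbouring extensions match at the foot of their common side, and this side has type $+1$ for both. By Lemma \ref{lem: glue} they match along the whole side. The region $\{y\leq h_-\}$ is treated identically in the coordinates $(-x,-y)$.
\end{proof}

\begin{corollary}\label{cor: infinity}
Let $(\M,g)$ be smooth, complete and simply connected with $\kappa<0$, and let $r$ be the distance from a point. In each of the following cases, $(\M,g)$ admits a $C^{1,1}$ isometric immersion into $\R^3$:
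\begin{enumerate}
\item $\limsup_{r\to\infty}r\,\big|\na\log|\kappa|\big|<4$;
\item $\kappa\leq-k^2$ outside a compact set and $\limsup_{r\to\infty}\big|\na\log|\kappa|\big|<4k$, for a constant $k>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Use geodesic coordinates based on a geodesic through the given point, so that $r\geq|y|$. By symmetry it suffices to verify \eqref{at infinity} for $y>0$.

In case (1) there is $q<1$ such that $|\kappa_y/(4\kappa)|\leq q/y$ for large $y$. By convexity, for $y\geq1$,
\[
B\leq1+yB_y\leq\Big(y+\frac1{B_y(x,1)}\Big)B_y.
\]
Hence $\beta\geq\big(y+1/B_y(x,1)\big)^{-1}-q/y$. This is positive for large $y$, locally uniformly in $x$.

In case (2), choose $y_0>0$ such that $\kappa\leq-k^2$ for $y\geq y_0$. Comparison gives $B_y/B\geq k\tanh(k(y-y_0))$ there. So $\beta>0$ for all large $y$.
\end{proof}

In particular, every complete negatively curved metric on the plane whose curvature equals $-1$ outside a compact set has a global $C^{1,1}$ isometric immersion into $\R^3$.

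\section{Conclusions}

We have shown that one sign condition, $\tg^1_{12}>0$, allows a piecewise smooth isometric immersion to be continued from an asymptotic front to infinity. If moreover $B_y>0$ and the initial piece is admissible, the continuation can be made a proper embedding. This gives proper $C^{1,1}$ isometric embeddings of all complete simply connected surfaces satisfying \eqref{condition}, among them $\HH^2$, and of all complete hyperbolic annuli (Theorems \ref{thm: main}, \ref{thm: H2} and \ref{thm: annuli}). Theorem \ref{thm: infinity} gives immersions when the condition holds only at infinity.

In terms of balance laws, the second fundamental forms of these surfaces are global, locally bounded, piecewise smooth weak solutions of the Gauss--Codazzi equations. Their jumps lie on characteristics. They are not obtained from an invariant region: the order of the two asymptotic directions is reversed from each cell to the next.

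Two questions are left open. First, the cells become thinner from layer to layer, and we do not know whether $\HH^2$ has a $C^{1,1}$ isometric embedding with bounded principal curvatures. No embedding can have a tubular neighbourhood of constant radius, since the area of geodesic discs grows exponentially. Second, our method does not decide whether some hypothesis like \eqref{condition} is necessary for a complete simply connected surface of negative curvature to embed in the class $C^{1,1}$.

\end{document}
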